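# Pairs of saddle connections on every Diophantine translation surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove an analogue, in every stratum of translation surfaces, of the quantitative Oppenheim theorems in signature (2,2). It applies to each surface satisfying an explicit Diophantine condition, in particular to every surface with algebraic periods and to the unfolding of every rational triangle. On such a surface, the number of pairs of saddle connections of length at most $R$ with bounded cross product is $O(R^2)$. It is asymptotic to the pair Siegel–Veech constant of the orbit closure times $R^2$ along any radii for which circle averages equidistribute, and hence along a set of radii of logarithmic density one. The main tool is a polynomial avoidance principle for rational subvarieties in period coordinates. We also show that the conclusions fail for a Baire-generic surface in every stratum except $\mathcal H(0)$.

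## 1. Introduction

Let $\mathcal H$ be a stratum of unit-area translation surfaces $x=(X,\omega,\Sigma)$, with marked points allowed. Let $\mathrm{Hol}(x)\subset\mathbb R^2$ be the set of holonomies of saddle connections, and put
$$N_A(x,R)=\#\{(z,w)\in \mathrm{Hol}(x)^2:\ |z|^2+|w|^2\le R^2,\ |z\wedge w|\le A\}.$$
Write $N(x,L)$ for the number of saddle connections of length at most $L$, and $\ell(x)$ for the length of the shortest one.

In $G=\mathrm{SL}_2(\mathbb R)$ let $a_t=\mathrm{diag}(2^t,2^{-t})$, $u_s=\left(\begin{smallmatrix}1&s\\0&1\end{smallmatrix}\right)$ and $P=\{a_tu_s\}$, and let $r_\theta$ be clockwise rotation by $\theta$. Let $\mathcal M=\overline{Gx}$, let $\mu$ be its affine probability measure, and let $\nu_t$ be the uniform probability measure on the circle $\{a_tr_\theta x\}$.

### Previous results

*Almost every surface.* Athreya–Cheung–Masur [ACM] proved that $N(\cdot,L)\in L^{2+\delta}$ for Masur–Veech measure, and Athreya–Fairchild–Masur [AFM] obtained quadratic asymptotics for pairs on almost every surface. Bonnafoux [Bo] extended both results to all affine measures.

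*Individual surfaces.* For Veech surfaces, Burrin–Fairchild [BF] proved the quadratic upper bound and Fenves [Fe] proved asymptotics. Fenves also proved asymptotics, with explicit constants, for Diophantine balanced torus covers. That proof uses the Margulis–Mohammadi extension [MM] of the Eskin–Margulis–Mozes theorem [EMMo]. See [EMV] for affine lattices.

All these pointwise results reduce to homogeneous dynamics. Beyond that setting, to my knowledge, even the bound $N_A=O(R^2)$ was not known for any explicit surface. As [Fe] notes, no analogue of [MM] was available even for branched covers of Veech surfaces.

*Counterexamples.* Fairchild–Fenves–Katipearachchi–Masur have announced (see [Fe]) surfaces, in strata with positive rel, for which $N_A\ge R^2\log R/\log\log R$ for arbitrarily large $R$.

### New results

Let $\Lambda=H_1(X,\Sigma;\mathbb Z)$, of rank $d$. Define the linear map $\sigma:\wedge^2\Lambda\to\mathbb R$ by $\sigma(\alpha\wedge\beta)=\mathrm{hol}(\alpha)\wedge\mathrm{hol}(\beta)$. It is constant along $G$-orbits.

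**Definition.** The surface $x$ is *Diophantine* if there are $c,K>0$ such that every $v\in\wedge^2\Lambda$ satisfies $\sigma(v)=0$ or $|\sigma(v)|\ge c\|v\|^{-K}$.

By Liouville's inequality, every surface whose periods are algebraic, up to $\mathrm{GL}_2(\mathbb R)$, is Diophantine. This includes the unfoldings of all rational triangles, and of all rational polygons with algebraic side lengths.

Almost every surface for every affine measure is also Diophantine. Indeed, the support is locally a linear space over a number field [Wr]. On this space the quadratic form $\sigma(v)$ is either zero or has a coefficient of size at least $c\|v\|^{-K}$, and Borel–Cantelli applies.

Call a sequence $R_j=2^{t_j}\to\infty$ *regular* for $x$ if $\nu_{t_j}\to\mu$.

**Theorem 1.** *Let $x$ be a Diophantine surface in any stratum.*

(a) *For every $A\ge0$ we have $N_A(x,R)=O(R^2)$. Moreover, there are $C,\delta>0$ such that $N_A(x,R)-N_0(x,R)\le CA^\delta R^2$ for all $A\le 1$ and all $R$.*

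(b) *Along every regular sequence, for all $A\ge0$ and $s>0$,*
$$R^{-2}N_A(x,R)\to c_A(\mathcal M),$$
$$R^{-2}\#\{(z,w)\in\mathrm{Hol}(x)^2:|z|,|w|\le R,\ \angle(z,w)\le s/R^2\}\to c'_s(\mathcal M).$$
*The limits are finite and depend only on $\mathcal M$ and on $A$ or $s$.*

By Eskin–Mirzakhani–Mohammadi [EMM] and Forni [Fo2], $\nu_t\to\mu$ along a set of $t$ of density one. So **for every Diophantine surface, (b) holds as $R\to\infty$ outside a set of logarithmic density zero.**

There is no exceptional set for branched covers of Veech surfaces [EMW], or for orbit closures of rank one and rel one [BSW, CWY]. Solan [So] has announced that $\nu_t\to\mu$ for every surface. We do not use this, but it would remove the exceptional set in all cases. The same exceptional set appears in the best published asymptotics for single saddle connections.

Equidistribution does not suffice for counting pairs, because the relevant test function is too large in the cusp. The following two estimates overcome this. Both hold for all $t$.

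**Theorem 2.** *If $x$ is Diophantine, there is $\delta>0$ such that for every $L$,*
$$\sup_{t\ge0}\int N(y,L)^{2+\delta}\,d\nu_t(y)<\infty .$$

**Theorem 3.** *If $x$ is Diophantine, there are $C,\delta>0$ such that the following holds for all $t\ge0$ and $0<\epsilon<1$. The set of surfaces with holonomy vectors $z,w$ satisfying $|z|,|w|\le\epsilon^{-\delta}$ and $0<|z\wedge w|\le\epsilon$ has $\nu_t$-measure at most $C\epsilon^\delta$.*

Some hypothesis on $x$ is needed, even in strata without rel.

**Theorem 4.** *Let $\mathcal H\ne\mathcal H(0)$ and $0<\psi(R)=o(\log R)$. For a residual set of $x\in\mathcal H$ and all $A>0$,*
$$\limsup_{R\to\infty}\frac{N_A(x,R)}{R^2\psi(R)}=\infty .$$

We do not compute the constants $c_A(\mathcal M)$, and our exponents are ineffective. On torus covers, neither our Diophantine condition nor that of [Fe] contains the other.

### Method

A small nonzero cross product places the surface near a $\mathrm{GL}_2$-invariant rational subvariety $V$ of period space. We show that, away from the singularities of $V$, the quantity $\mathrm{height}(V)^2\cdot\mathrm{dist}(\cdot,V)$ grows exponentially in most directions. Induction on $\dim V$ then gives Theorem 3. The use of heights and the Nullstellensatz is inspired by the homogeneous avoidance principle of Lindenstrauss–Margulis–Mohammadi–Shah [LMMS]. In moduli space, [EMM] proves avoidance for one fixed affine invariant submanifold.

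For Theorem 2, we show that the Eskin–Masur bound on $N(y,L)$ can be nearly attained only if a small cross product was already visible before the excursion into the cusp.

## 2. Preliminaries

Logarithms are to base 2. Constants $C,c>0$ may change from line to line. We use three theorems. They extend to marked points by passing to covers ramified at every point above $\Sigma$.

* **(Q1)** [EMi] Every $P$-invariant probability measure on $\mathcal H$ is $G$-invariant.
* **(Q2)** [Fo1] For every ergodic $a_t$-invariant probability measure, the second Kontsevich–Zorich exponent is less than 1. Thus all exponents on $\ker(\mathrm{hol})\subset\Lambda\otimes\mathbb R$ lie in $(-1,1)$.
* **(Q3)** [EMa, Theorem 5.1] For $p>1$ and $L>0$, we have $N(y,L)\le C\ell(y)^{-p}$ on $\mathcal H$.

**Norms.** Choose Euclidean norms on $H^1(X,\Sigma;\mathbb R)$ that depend continuously on the surface and are uniformly comparable to the continuous norm $\sup_\gamma|\xi(\gamma)|/|\gamma|$ of [AGY]. Here $\gamma$ runs over saddle connections. In the dual norm, a path $\gamma$ with endpoints in $\Sigma$ has $\|\gamma\|\le C|\gamma|$.

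Let $E=\mathrm{Hom}(\Lambda,\mathbb R^2)$. An element $g\in G$ identifies the lattices $\Lambda$ of $y$ and $gy$, and maps $E_y\to E_{gy}$ by $\xi\mapsto g\circ\xi$. On any fixed tensor bundle built from $E$, this cocycle has norm at most $C\|g\|^C$. The period point $\omega\in E$ is equivariant, and $\|Y\omega\|\asymp\|Y\|$ for $Y\in\mathfrak{gl}_2(\mathbb R)$.

We also need integral coordinates:

**(2.1)** *There is a basis of $\Lambda$ in which $\|\cdot\|_y$ is within a factor $C\ell(y)^{-3}$ of the coordinate norm.*

To see this, choose the basis among the edges of a Delaunay triangulation. The triangles have circumradius at most $C/\ell$ [MS] and sides at least $\ell$, so their altitudes are at least $c\ell^3$. A class bounded by 1 on the edges is therefore represented by a piecewise constant form of norm at most $C\ell^{-3}$. The opposite inequality holds because the edges have length at most $C/\ell$.

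**The random walk.** Let $\xi_1,\xi_2,\dots$ be independent and uniform on $\{0,1,2,3\}$. Put $s_n=\sum_{j\le n}\xi_j4^{-j}$ and $g_n=a_nu_{s_n}$, and write $y_n=g_ny$. Then $g_{n+k}g_n^{-1}$ is independent of $g_n$ and distributed like $g_k$. Also $\|g_n^{\pm1}\|\le2^{n+1}$.

For $0\ne v\in\mathbb R^2$ and $1<p<2$,
$$\mathbb P(|g_nv|<\rho)\le C\rho2^{-n}/|v|,\qquad \mathbb E|g_nv|^{-p}\le C_p2^{-(2-p)n}|v|^{-p}.\tag{2.2}$$
Indeed, the event is empty unless $\rho\ge2^{-n-1}|v|$, and it confines $s_n$ to an interval of length $C\rho2^{-n}/|v|$. The second bound follows by integration.

For $0\le\theta<\pi/4$, let $n=\lfloor t\rfloor$ and let $s_n$ be the $n$-digit truncation of $\tan\theta$ in base 4. Then $a_tr_\theta g_n^{-1}$ is uniformly bounded. Applying this to eight rotations of $x$, it suffices to prove Theorems 2 and 3 with the law of $x_n$ in place of $\nu_t$.

## 3. Short saddle connections

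A *system* $\mathcal S$ is a set of pairwise non-crossing saddle connections, called its edges. Let $e$ be the number of edges of a triangulation. The *components* of $\mathcal S$ are those of the complement of $\mathcal S\cup\Sigma$. A component is a *triangle* if it is a Euclidean triangle bounded by three edges. A system has at most $e$ edges and at most $e$ triangles.

The first lemma is a version of the enlargement of complexes used in [MS, EMa].

**Lemma 3.1.** *Let $O$ be a component that is not a triangle and whose sides have length at most $b$. If a saddle connection $\beta$ crosses a side of $O$, then $O$ contains a saddle connection, not in $\mathcal S$, of length at most $|\beta|+2b$.*

*Proof.* Suppose first that $O$ has a corner of angle less than $\pi$, between sides $AB$ and $AC$. Grow homothetic copies of the triangle $ABC$ from $A$, until the moving side has a point of $\Sigma$ in its interior or reaches $BC$. No edge enters the resulting triangle, since it would have to cross $AB$ or $AC$, or start inside the corner. If we met a point of $\Sigma$, join it to $A$. Otherwise take $BC$, which is not in $\mathcal S$ because $O$ is not a triangle.

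Suppose now that there is no such corner. The universal cover of the completion of $O$ is CAT(0), and its boundary components are geodesics. An arc of $\beta$ leaves one boundary component transversally, and so cannot end on the same one. Join a vertex within distance $b$ of its start to a vertex within distance $b$ of its end, choosing these on the sides met by the arc (or taking its endpoint, if that is in $\Sigma$). This geodesic has length at most $|\beta|+2b$ and does not lie in the boundary. It therefore contains the required saddle connection. ∎

**Lemma 3.2.** *For $p>1$ and $\lambda\le L$, we have $N(y,\lambda)\le C_{p,L}(\lambda/\ell(y))^p$.*

*Proof.* By (Q3) we may assume that $\lambda$ is small and $\ell(y)\le\lambda$. Start with the empty system. If a saddle connection of length at most $\lambda$ meets a non-triangular component, add it when it crosses no edge, and otherwise add the edge given by Lemma 3.1. The process stops with all edges of length at most $3^e\lambda$.

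Glue the triangles of the final system along common edges, and let $K$ be a connected piece. Each saddle connection of length at most $\lambda$ is an edge or lies in such a piece. Since $K$ has area $O(\lambda^2)$, it has boundary.

Take a copy of $K$ rotated by $\pi$. Join each boundary edge to its copy by a rectangle of area $\lambda^2$, and glue the two remaining sides of that rectangle together. The result is a closed translation surface of area $\asymp\lambda^2$, in one of finitely many strata. The new cylinders have height at least $c\lambda$, so its shortest saddle connection has length at least $c\ell(y)$. Rescale to unit area and apply (Q3). ∎

Next we prove a relative form of the integral inequality of [EMa, At]. For a system $\Gamma$, let $\ell_\Gamma$ be the length of the shortest saddle connection not in $\Gamma$.

**Lemma 3.3.** *Suppose all components of $\Gamma$ have area at least $a$, where $0<a\le1$. For $1<p<2$ and $0<q<2-p$,*
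$$\mathbb E\,\ell_\Gamma(y_n)^{-p}\le C_{p,q}\big(2^{-qn}\ell_\Gamma(y)^{-p}+a^{-p/2}\big).$$

*Proof.* Call a triangle *small* if its area is less than $a/e$. Call an edge of a system *exposed* unless it has small triangles on both sides.

Every system $\mathcal S\not\subset\Gamma$ has an exposed edge outside $\Gamma$. Otherwise its small triangles would form a nonempty region of area less than $a$ with boundary in $\Gamma$.

Let $b_g(\mathcal S)$ be the largest length on $gy$ of an exposed edge. Fix a large $k$, put $M=4^{k+2}$, and define
$$F(g)=\min_{\mathcal S\not\subset\Gamma}M^{-|\mathcal S|}b_g(\mathcal S).$$
Then $M^{-e}\ell_\Gamma(gy)\le F(g)\le\ell_\Gamma(gy)$.

Let $\mathcal S$ attain $F(g_k)$, and put $b=b_{g_k}(\mathcal S)$. If $b^2\ge a/e$, then $F(g_k)^{-p}\le C_ka^{-p/2}$.

Otherwise, every exposed edge bounds a non-triangular component all of whose sides are exposed. Let $\gamma$ be the exposed edge that is longest on $y$. We claim that no saddle connection $\beta$ with $|\beta|\le|\gamma|$ on $y$ crosses $\gamma$. Such a $\beta$ would have length at most $4^{k+1}b$ on $y_k$. Lemma 3.1 would then add to $\mathcal S$ an edge shorter than $Mb$, without exposing any old edge. This contradicts minimality.

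Saddle connections on $y$ with the property just claimed do not cross each other. So $\gamma$ lies in a set of at most $e$ elements that is determined by $y$. Moreover $F(g_k)\ge F(1)|g_k\gamma|/|\gamma|$. By (2.2),
$$\mathbb EF(g_k)^{-p}\le eC_p2^{-(2-p)k}F(1)^{-p}+C_ka^{-p/2}.$$
Choose $k$ so that the first coefficient is at most $2^{-qk}$, and iterate. ∎

Taking $\Gamma=\emptyset$, and using Jensen's inequality for the second bound, we get
$$\sup_n\mathbb E\,\ell(y_n)^{-p}<\infty\quad(1<p<2),\qquad \mathbb E\,\ell(y_n)^{-1}\le C(2^{-n/6}\ell(y)^{-1}+1).\tag{3.1}$$

The next proposition restricts the surfaces for which (Q3) is nearly sharp.

**Proposition 3.4.** *Let $L\ge1$ and $\eta>0$. Suppose that the saddle connections of $y$ shorter than $\rho$ are parallel, and that the system $\Gamma$ they form has all components of area at least $a$. If $0<\epsilon\le\min(\ell(y),\rho,a,1/2)$, then*
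$$N(y,L)\le C_{L,\eta}\,\epsilon^{-\eta}\big(\rho^{-1}+(\epsilon a)^{-1/2}\big).$$

*Proof.* Rotate so that $\Gamma$ is horizontal. There are at most $e$ horizontal saddle connections.

The nonzero vertical components of saddle connections of length at most $L$ occupy $O(\log(1/\epsilon))$ dyadic ranges. Indeed, by (2.1), any $d+1$ of their classes satisfy a nontrivial integer relation with coefficients at most $C\epsilon^{-3d}$. So there cannot be $d+1$ nonzero vertical components with all successive ratios above $C'\epsilon^{-3d}$.

It remains to count the $\beta=(\beta_1,\beta_2)$ with $|\beta_1|\le L$ and $h\le\beta_2<2h$, for a fixed $h\le L$. Put $\alpha=\sqrt{h/L}$ and $y'=\mathrm{diag}(\alpha,\alpha^{-1})y$. On $y'$ these satisfy $|\beta_1|\le\alpha L\le\beta_2<2\alpha L$. We count those with $-\beta_1/\beta_2\in[0,1]$. The others are counted in the same way on $u_{-1}y'$.

Choose $n$ minimal with $4^n\epsilon>3L$, and put $\lambda=3\alpha L2^{-n}$. With probability at least $4^{-n}$ we have $|s_n+\beta_1/\beta_2|\le4^{-n}$, and then $|g_n\beta|\le\lambda$. The edges of $\Gamma$ have length at least $2^n\alpha\epsilon>\lambda$ on $y'_n$. Hence Lemma 3.2 gives $N(y_n',\lambda)\le C(\lambda/\ell_\Gamma(y_n'))^p$.

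Since $\ell_\Gamma(y')\ge\alpha\rho$ and $\alpha\le1$, Lemma 3.3 bounds the count by
$$C4^n\lambda^p\big(2^{-qn}(\alpha\rho)^{-p}+a^{-p/2}\big)\le C\big(2^{(2-p-q)n}\rho^{-p}+2^{(2-p)n}a^{-p/2}\big).$$
As $2^n\asymp\epsilon^{-1/2}$, taking $p$ and $q$ close to 1 finishes the proof. ∎

## 4. Growth of subspaces

For a subspace $U$ of a fibre of a tensor bundle, let $[U]_g$ be the logarithm of the factor by which $g$ multiplies volume on $U$.

Let $F\subset E^*$ be the annihilator of $\mathfrak{gl}_2\cdot\omega$. This is the invariant subbundle $\ker(\mathrm{hol})\otimes(\mathbb R^2)^*$. Its exponents have the form $\lambda\pm1$ with $|\lambda|<1$, by (Q2). In particular **none of them is zero**.

**Proposition 4.1.**

(a) *Given a tensor bundle and $\eta>0$, there are $C,c>0$ such that every subspace $U$ of the fibre at any $y$ satisfies*
$$\mathbb P([U]_{g_n}\le-\eta n)\le C\ell(y)^{-1}2^{-cn}.$$

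(b) *There are $C,c,c_0>0$ such that all $U_1\subset U\subset F_y$ with $\dim U/U_1=1$ satisfy*
$$\mathbb P([U]_{g_n}+[U_1]_{g_n}\le c_0n)\le C\ell(y)^{-1}2^{-cn}.$$

*Proof.* **Step 1: no negative exponents.** This step is in the spirit of [BEW]. Let $\hat\nu$ be a $P$-invariant probability measure on the projectivization of a tensor bundle $\mathcal E$. We claim that $\chi(v)=\lim t^{-1}\log\|a_tv\|$ is nonnegative almost everywhere. The projection $\nu$ of $\hat\nu$ to $\mathcal H$ is $G$-invariant by (Q1).

Let $\mathcal E^-_y$ be the subspace of those $v$ for which $\|a_tgv\|$ decays exponentially for Haar-almost every $g$. This family is measurable and $G$-equivariant. Hence $g\mapsto\int[\mathcal E^-_y]_g\,d\nu$ is a homomorphism $G\to\mathbb R$, and so it vanishes. On the other hand, by Fubini and invariance, $a_t$ contracts $\mathcal E^-_y$ exponentially for $\nu$-almost every $y$. Birkhoff's theorem now gives $\mathcal E^-=0$ almost everywhere.

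The function $\chi$ is $a_t$-invariant, and therefore $u_s$-invariant modulo $\hat\nu$ by Mautner's lemma. So for almost every $v$ with $\chi(v)<0$, we have $\chi(u_sv)<0$ for almost every $s$. Lower triangular matrices do not change $\chi$. Thus $v\in\mathcal E^-$, which proves the claim.

**Step 2: positive averages.** For (a), let $Z$ be a Grassmannian bundle and put $\phi(a_tu_s,U)=[U]_{a_tu_s}+\eta t$. For (b), let $Z$ be the bundle of pairs $(U_1,U)$ and put $\phi(g,\cdot)=[U]_g+[U_1]_g$. In both cases $\phi$ is a continuous additive $P$-cocycle, bounded uniformly on $Z$ over compact subsets of $P$. We claim that
$$\int\phi(a_1,z)\,d\hat\nu(z)>0\quad\text{for every $P$-invariant probability measure $\hat\nu$ on $Z$.}\tag{4.1}$$
For (a), apply Step 1 to an exterior power. For (b), the volume growth rates of $U$ and $U_1$ are nonnegative by Step 1. By Oseledets' theorem their difference is an exponent of $F$, hence nonzero. So their sum is positive.

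**Step 3: large deviations.** Put $f=\log(C/\ell)\ge0$. There is $\epsilon\in(0,1/6)$ such that
$$\mathbb E\phi(g_k,z)\ge\epsilon k\quad\text{whenever }k\ge1/\epsilon\text{ and }f(z)\le\epsilon k.$$
Otherwise, take counterexamples $(k_i,z_i)$ with $\epsilon\to0$. The measures $k_i^{-1}\int_0^{k_i}\!\int_0^1\delta_{a_tu_sz_i}\,ds\,dt$ are tight by (3.1). Any limit is $P$-invariant and violates (4.1).

Consider
$$\Psi=\phi(g_k,z)+B\big(f(z)-f(g_kz)\big).$$
We use (3.1) and Jensen's inequality. If $f(z)\le\epsilon k$, then $\mathbb E\Psi\ge\epsilon k-BC$. If $f(z)>\epsilon k$, then $\mathbb E\Psi\ge-Ck+B(\epsilon k-C)$. Choose $B$ and then $k$ so that $\mathbb E\Psi\ge1$ for all $z$.

The variable $\Psi$ is uniformly bounded. By Azuma's inequality over $j$ consecutive blocks,
$$\phi(g_{jk},z)+Bf(z)\ge j/2$$
with probability at least $1-2^{-cj}$. If $Bf(z)\le j/4$, this gives the proposition. If $Bf(z)>j/4$, the asserted bound exceeds 1 for suitable $C,c$. ∎

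## 5. Avoidance

Let $B(T,S)$ be the set of surfaces $y$ for which some $v\in\wedge^2\Lambda$ satisfies
$$\|v\|_y\le2^T,\qquad0<|\sigma(v)|\le2^{-S}.$$
Theorem 3 follows from the next statement.

**Theorem 5.1.** *If $x$ is Diophantine, there are $K,C,c>0$ such that $\mathbb P(x_n\in B(T,KT))\le C2^{-cT}$ for all integers $n\ge0$ and $T\ge1$.*

### 5.1 Algebraic bounds

**Lemma 5.2.** *Given $D$ and the number of variables, there is an integer $C$ with the following property. Let $I\subset\mathbb Q[X]$ be generated by integer polynomials $f_1,\dots,f_r$ of degree at most $D$, with coefficients bounded by $H\ge2$. Call an integer polynomial controlled if its degree is at most $C$ and its coefficients are bounded by $H^C$.*

(a) *$I$ has at most $C$ minimal primes $\mathfrak p_i$. Each is generated by controlled polynomials, and $(\prod\mathfrak p_i)^C\subset I$.*

(b) *If an integer polynomial $f\in I$ obeys the same bounds as the $f_i$, then $af=\sum A_if_i$ with controlled $A_i$ and a controlled constant $a\ne0$.*

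(c) *If $I$ is prime of codimension $k$, and $J$ is a $k\times k$ Jacobian minor of $f_1,\dots,f_k$, then $J^CI\subset(f_1,\dots,f_k)+I^2$.*

*Proof.* Uniform degree bounds for ideal membership, ideal quotients and minimal primes are classical. So are bounds on the number of minimal primes and on the exponent in the Nullstellensatz; see [DS]. Part (b) follows by Cramer's rule.

For (c), consider a complex zero of $I$ at which $J\ne0$. There $f_1,\dots,f_k$ define a smooth germ of codimension $k$, so they generate $I$ locally. Thus $J$ vanishes on the support of $I/((f_1,\dots,f_k)+I^2)$, and a bounded power of $J$ annihilates this module.

Only the coefficient bound in (a) remains; compare [Gö]. Suppose $(I_j,H_j)$ is a counterexample for $C=j$. In an ultrapower $\mathbb Q^*$, the sequences of rationals of height $H_j^{O(1)}$ form a subfield $\mathbb K$. It is algebraically closed in $\mathbb Q^*$, by the rational root theorem.

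The generators of the $I_j$ define an ideal of $\mathbb K[X]$. Its minimal primes remain prime in $\mathbb Q^*[X]$, because the field extension is regular. Primality and inclusion of ideals are first-order conditions on generators of bounded degree [DS]. So for almost all $j$ we obtain primes containing $I_j$, with generators of bounded degree and height $H_j^{O(1)}$, such that a power of their product lies in $I_j$. They include all minimal primes of $I_j$, a contradiction. ∎

### 5.2 Height and proximity

Fix $y\in\mathcal H$ and identify $\Lambda$ along its orbit. A *variety* $V$ will mean the complex zero set of a nonzero $\mathrm{GL}_2$-invariant prime ideal $I(V)\subset\mathbb Q[E]$. Each $v\in\wedge^2\Lambda$ defines a quadratic form $Q_v$ on $E$ with $Q_v(\omega)=\sigma(v)$.

Put $D_{2d-1}=2$. Choose $D_{m-1}\ge D_m$ at least as large as the constant of Lemma 5.2 for degree $2dD_m$. Call a variety $V$ of dimension $m$ *admissible* if

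* $I(V)$ is generated in degrees at most $D_m$, and
* $I(V)$ contains some $Q_v$ with $\sigma(v)\ne0$.

Let $\Delta_V$ be the real span of the elements of $I(V)$ of degree at most $D_m$. Let $\mathrm{ev}:\Delta_V\to\mathbb R$ and $\nabla:\Delta_V\to E^*$ give the value and the differential at the period point. Using the norms and period point of $y_n$, define the *height* and *proximity*
$$h_n(V)=\log\mathrm{covol}(\Delta_V\cap\mathbb Z[E]),\qquad\kappa_n(V)=-\log\|\mathrm{ev}\|.$$

The maps $\mathrm{ev}$ and $\nabla$ are equivariant. The group $G$ preserves $\Delta_V$ and acts on it with determinant 1. So increments of $h_n(V)$ are the quantities $[\Delta_V]$ of §4. Both $h_n$ and $\kappa_n$ change by $O(1)$ in one step.

**Lemma 5.3.** *There is $C$, depending only on $\mathcal H$, such that the following hold when $S\ge T\ge1$ and $\ell(y_n)\ge2^{-T}$. We use the coordinates (2.1) at $y_n$, and all varieties are admissible.*

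(i) *$h_n(V)\ge-CT$. If $h_n(V)\le4T$, then $\Delta_V$ has a basis of integer polynomials with coefficients bounded by $2^{CT}$.*

(ii) *If $h_n(V)\le4T$ and $y_n\notin B(CT,S)$, then $\kappa_n(V)\le S+CT$.*

(iii) *If $y_n\in B(T,CS)$, then some $V$ has $h_n(V)\le CT$ and $\kappa_n(V)>S$.*

(iv) *Suppose that no $W$ of dimension less than $m$ has $h_n(W)\le CT$ and $\kappa_n(W)>S$. Then at most one $V$ of dimension $m$ has $h_n(V)\le3T$ and $\kappa_n(V)\ge CS$. For this $V$, some Jacobian minor of order $k=2d-m$ of the basis in (i) has absolute value at least $2^{-CS}$ at $\omega$.*

*Proof.* Part (i) follows from (2.1) and Minkowski's second theorem.

For (ii), the rational space $\{v:Q_v\in\Delta_V\}$ is spanned by integer vectors of norm $2^{O(T)}$. One of them has $0<|\sigma(v)|\le2^{O(T)-\kappa_n(V)}$.

For the other parts we use the following observation. Let $I$ have integer generators of bounded degree, with coefficients $2^{O(T)}$ and with values at $\omega$ bounded by $2^{-S'}$. Suppose all minimal primes of $I$ define admissible varieties $W_i$. By Lemma 5.2(a) and homogeneity of these primes, each $\Delta_{W_i}$ has an integer basis with coefficients $2^{O(T)}$. In particular $h_n(W_i)=O(T)$.

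From each of these bases take the element with the largest absolute value at $\omega$. A bounded power of their product lies in $I$. By Lemma 5.2(b), some $W_i$ has
$$\kappa_n(W_i)\ge cS'-O(T).$$
If instead $I$ is the unit ideal, Lemma 5.2(b) gives $S'=O(T)$.

For (iii), apply the observation to $(Q_v)$. For (iv), apply it to $I(V)+I(V')$ with $V\ne V'$, and to the ideal generated by $I(V)$ and the Jacobian minors of order $k$. The zero sets are $V\cap V'$ and the singular locus of $V$. Both are invariant and have dimension less than $m$. Their components are invariant because $\mathrm{GL}_2$ is a connected algebraic group, and they are admissible by the choice of $D_{m-1}$. ∎

### 5.3 Moving away from one variety

Fix an integer $M\ge1$. All parameters below are integers. Call an event *negligible* if its probability is at most $C_M\ell(y)^{-1}2^{-c_MT}$, where $C_M,c_M>0$ depend only on $M$ and $\mathcal H$. **All other constants in §§5.3–5.4 depend only on $\mathcal H$.**

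We may assume that $T$ is large, and a union of $O((MT)^2)$ negligible events is negligible. By (3.1), we may assume that $\ell(y_n)\ge2^{-T}$ for all $n\le MT$. Also by (3.1), if we apply Proposition 4.1 from time $n$, for at least $cT$ steps, to subspaces determined by $g_n$, then its failure is negligible.

**Lemma 5.4.** *There is an integer $b$ with the following property. Let $1\le m<2d$, $S\ge T$ and $0\le n_1\le MT$. Consider the condition*

(H) *no admissible $W$ of dimension less than $m$ has $h_n(W)\le bT$ and $\kappa_n(W)>S$ for any $n\in[n_1,MT]$.*

*Outside a negligible event, (H) implies the following. If $V$ is admissible of dimension $m$, $n\in[n_1,MT]$, $h_n(V)\le T$ and $\kappa_n(V)>bS$, then*
$$h_{n_1}(V)\le2T,\qquad\kappa_n(V)\le\kappa_{n_1}(V)+bS-(n-n_1)/b .$$

*Proof.* Let $b_1$ be the constant of Lemma 5.3. We will choose successively larger constants $b_2,b_3,b$. All times lie in $[n_1,MT]$.

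Call an admissible $V$ of dimension $m$ *near* at time $n$ if $h_n(V)\le3T$ and $\kappa_n(V)\ge b_1S$. Under (H), the conclusion of Lemma 5.3(iv) holds at every time. Whenever that conclusion holds at time $n$, the near variety is unique if it exists, and so it is determined by $g_n$. We apply Proposition 4.1 only to subspaces built from such a variety.

**Step 1: heights do not drop.** Outside a negligible event,
$$V\text{ near at time }n\ \Longrightarrow\ h_{n'}(V)\ge h_n(V)-T\quad\text{for all }n'\in[n,MT].\tag{5.1}$$
For $n'-n\le cT$ this is automatic. For larger $n'-n$, apply Proposition 4.1(a) to $\Delta_V$ with $\eta=1/M$.

**Step 2: $2h-\kappa$ increases.** Put $\tau=b_2S$. We claim that, outside a negligible event, if $V$ is near at times $n$ and $n+\tau$ and $\kappa_n(V)\ge b_3S$, then
$$(2h-\kappa)_{n+\tau}(V)-(2h-\kappa)_n(V)\ge c_0\tau/4.\tag{5.2}$$

Work first at time $n$, and put $\epsilon=2^{-\kappa_n(V)}$. Order the basis $f_1,\dots,f_r$ of Lemma 5.3(i) so that a minor $J$ of $f_1,\dots,f_k$ has $|J(\omega)|\ge2^{-b_1S}$. By Lemma 5.2(b) and (c), for each $i>k$,
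$$a_iJ^Cf_i=\sum_{j\le k}A_{ij}f_j+\sum_{j,l}B_{ijl}f_jf_l,$$
where $a_i$ is a nonzero integer, degrees are bounded, and coefficients are $2^{O(T)}$. Put
$$\tilde f_i=f_i-\sum_{j\le k}\frac{A_{ij}(\omega)}{a_iJ(\omega)^C}f_j .$$
Evaluating and differentiating the identity at $\omega$ gives
$$|\tilde f_i(\omega)|\le2^{O(S)}\epsilon^2,\qquad\|\nabla\tilde f_i\|\le2^{O(S)}\epsilon .$$

Let $\Delta_0$ be the span of the $\tilde f_i$. Define linear maps $\mathrm{ev}'$ and $\nabla'$ on $\Delta_V$ as follows. Both vanish on $\Delta_0$. For $j\le k$, put $\mathrm{ev}'f_j=f_j(\omega)$, and let $\nabla'f_j$ be the orthogonal projection of $\nabla f_j$ to $F$.

The space $\Delta_V$ is stable under $\mathfrak{gl}_2$. Hence $|\nabla f(Y\omega)|\le C\epsilon\|Y\|\|f\|$ for $f\in\Delta_V$, and $\nabla f$ lies within $C\epsilon\|f\|$ of $F$. The basis $f_1,\dots,f_k,\tilde f_{k+1},\dots,\tilde f_r$ and its dual basis have norms at most $2^{O(S)}$. Therefore
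$$\|\mathrm{ev}-\mathrm{ev}'\|\le2^{O(S)}\epsilon^2,\qquad\|\nabla-\nabla'\|\le2^{O(S)}\epsilon .$$

Transport these maps to time $n+\tau$. The two errors are then at most $2^{C\tau}\epsilon^2$ and $2^{C\tau}\epsilon$, while $\|\mathrm{ev}\|\ge2^{-C\tau}\epsilon$. At both times, $\|\nabla\|\le C$, and the $k$-th singular value of $\nabla$ is at least $2^{-O(S)}$ by Lemma 5.3(iv). So if $b_3$ is large in terms of $b_2$, the following hold at both times:

* $\|\mathrm{ev}'\|$ and $\|\mathrm{ev}\|$ agree up to a factor 2;
* $\nabla'$ maps $\Delta_V/\Delta_0$ isomorphically onto a subspace $U\subset F$, with distortion $2^{O(S)}$.

The implied constants do not depend on $b_2$ or $b_3$.

Write $\mathrm{ev}'=\varphi\circ\nabla'$ with $0\ne\varphi\in U^*$, and let $U_1=\ker\varphi$. Let $[\,\cdot\,]$ denote volume growth from time $n$ to time $n+\tau$. The increment of $h$ is $[\Delta_0]+[U]+O(S)$. The increment of $\log\|\varphi\|$ is $[U_1]-[U]$, so that of $-\kappa$ is $[U_1]-[U]+O(S)$. Thus the left side of (5.2) equals
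$$2[\Delta_0]+[U]+[U_1]+O(S).$$
The three subspaces are determined at time $n$. By Proposition 4.1, outside a negligible event, $[\Delta_0]\ge-c_0\tau/4$ and $[U]+[U_1]\ge c_0\tau$. Taking $b_2$ large proves (5.2).

**Step 3: conclusion.** Let $V$ and $n$ be as in the statement. Let $n_0\ge n_1$ be minimal such that $h(V)\le3T$ and $\kappa(V)\ge b_3S$ throughout $[n_0,n]$. By (5.1), $h_{n_0}(V)\le2T$.

Divide $[n_0,n]$ into blocks of length $\tau$ and a remainder. By (5.2), and since $|h|\le CT$ on this interval,
$$\kappa_n(V)\le\kappa_{n_0}(V)+C\tau-c_0(n-n_0)/4.$$
Suppose $n_0>n_1$. Since $h_{n_0-1}(V)\le3T$, minimality forces $\kappa_{n_0}(V)\le b_3S+O(1)$. Then $\kappa_n(V)\le bS$ if $b$ is large, a contradiction. So $n_0=n_1$, and the lemma follows. ∎

### 5.4 Induction on dimension

**Proposition 5.5.** *For each $m$ there is $C_m$ with the following property. Let $K\ge1$ and $y\notin B(C_mT,KT)$. Outside a negligible event, whenever $n\le MT$ and $V$ is admissible with $\dim V\le m$ and $h_n(V)\le T$, we have*

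(i) *$\kappa_n(V)\le C_mKT$;*

(ii) *$\kappa_n(V)\le C_mT$ if $n\ge C_mKT$.*

*Proof.* For $m=0$, the only variety is $\{0\}$, and its proximity is $O(1)$.

Assume the statement for $m-1$, and put $C'=2bC_{m-1}$. Apply it with $2bT$ in place of $T$, which is allowed if $C_m$ is large. Admissible $W$ of dimension less than $m$ with $h_n(W)\le2bT$ then satisfy $\kappa_n(W)\le C'KT$ for all $n\le2MT$. They satisfy $\kappa_n(W)\le C'T$ once $n\ge C'KT$.

Apply Lemma 5.4 with $2T$ in place of $T$, with $S=C'KT$ and $n_1=0$. Let $\dim V=m$ and $h_n(V)\le2T$. Either $\kappa_n(V)\le bS$, or else $h_0(V)\le4T$ and $\kappa_n(V)\le\kappa_0(V)+bS$. In the second case $\kappa_0(V)\le KT+CT$ by Lemma 5.3(ii). Hence
$$h_n(V)\le2T\ \Longrightarrow\ \kappa_n(V)\le C''KT,\tag{5.3}$$
which proves (i).

For (ii), apply Lemma 5.4 with $S=C'T$ and $n_1=C'KT$. We may assume $n_1\le MT$. Using (5.3) at time $n_1$, we find that $h_n(V)\le T$ implies
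$$\kappa_n(V)\le bC'T+\max\big(0,\ C''KT-(n-n_1)/b\big).$$
This proves (ii). ∎

Combine the case $m=2d-1$, at a constant multiple of the scale $T$, with Lemma 5.3(iii). We obtain an integer $C_*\ge2$ such that, if $y\notin B(C_*T,KT)$, then outside a negligible event
$$y_n\notin B(T,C_*KT)\ \text{ for }n\le MT,\qquad y_n\notin B(T,C_*T)\ \text{ for }C_*KT\le n\le MT.\tag{5.4}$$

### 5.5 Proof of Theorem 5.1

Since $x$ is Diophantine, there is an integer $K_0\ge1$ such that $x\notin B(C_*T,K_0T)$ for all $T\ge1$. Put
$$K=C_*K_0,\qquad M=C_*^2K,\qquad q(n,T)=\mathbb P(x_n\in B(T,KT)).$$
If $n\le MT$, the first half of (5.4) gives $q(n,T)\le C2^{-cT}$.

If $n>MT$, condition on $y=x_{n-MT}$ and apply the second half of (5.4), with $C_*K$ in place of $K$. Since $B(T,KT)\subset B(T,C_*T)$, and $\mathbb E\ell(y)^{-1}$ is bounded by (3.1), we get
$$q(n,T)\le q(n-MT,\,C_*T)+C2^{-cT}.$$
Iterate until the first case applies. This gives $q(n,T)\le C\sum_{j\ge0}2^{-cC_*^jT}\le C'2^{-cT}$. ∎

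## 6. Proof of Theorem 2

We may assume $L\ge1$. We find $\eta>0$, independent of $L$, such that
$$\mathbb P(N(x_n,L)>H)\le CH^{-2-\eta}\tag{6.1}$$
for all $n$ and all large $H$. This implies the theorem.

Let $\eta<1/10$ be small, and put
$$\epsilon=H^{-1-\eta},\qquad\rho=H^{-1+\eta},\qquad a=H^{-1/2},\qquad j=\lfloor(1-2\eta)\log H\rfloor .$$
By (3.1) with $p$ close to 2, we have $\mathbb P(\ell(x_n)<\epsilon)\le CH^{-2-\eta}$.

Suppose now that $\ell(x_n)\ge\epsilon$ and $N(x_n,L)>H$. Note that $\epsilon^{-\eta/2}(\rho^{-1}+(\epsilon a)^{-1/2})=o(H)$. By Proposition 3.4, the set $\Gamma$ of saddle connections shorter than $\rho$ on $x_n$ therefore satisfies one of the following:

1. it contains two non-parallel elements;
2. it is parallel and has a component $O$ of area less than $a$.

In both cases $\Gamma\ne\emptyset$. So $2^{n+1}\rho\ge\ell(x)$, and $n\ge j$ for large $H$. On $y=x_{n-j}$, all elements of $\Gamma$ have length at most $2^{j+1}\rho\le1$.

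We claim that some $v\in\wedge^2\Lambda$ satisfies
$$\|v\|_y\le C,\qquad0<|\sigma(v)|\le H^{-1/2}.\tag{6.2}$$
In case 1, take the wedge of the two elements, for which $|\sigma(v)|\le\rho^2$.

In case 2, work on $y$ and let $\gamma$ be the longest side of $O$. Push $\gamma$ perpendicularly into $O$ to form a maximal open rectangle avoiding $\Gamma\cup\Sigma$, of height $h>0$. It is embedded, since no trajectory has returned to $\gamma$. Hence $h|\gamma|<a$. Its closed top side contains a point of $\Sigma$, for otherwise it would lie inside a longer side of $O$. Let $\beta$ be the segment from an endpoint of $\gamma$ to this point. Then $|\sigma(\gamma\wedge\beta)|=h|\gamma|$, and $\|\gamma\wedge\beta\|\le C|\gamma|(|\gamma|+h)\le2C$. This proves (6.2).

Let $\mathcal B$ be the event that $y$ satisfies (6.2). By Theorem 5.1, $\mathbb P(\mathcal B)\le CH^{-\delta_0}$, where $\delta_0>0$ does not depend on $\eta$.

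Given $y$, we bound the probability that a saddle connection of length at most 1 becomes shorter than $\rho$ after $j$ further steps. By (2.2), and by Lemma 3.2 summed over dyadic lengths, it is at most
$$C\rho2^{-j}\sum_{|\gamma|\le1}|\gamma|^{-1}\le CH^{-2+3\eta}\ell(y)^{-5/4}.$$
By Hölder's inequality and (3.1),
$$\mathbb E\big[1_{\mathcal B}\,\ell(y)^{-5/4}\big]\le\mathbb P(\mathcal B)^{1/3}\big(\mathbb E\,\ell(y)^{-15/8}\big)^{2/3}\le CH^{-\delta_0/3}.$$
Choosing $\eta\le\delta_0/12$ proves (6.1). ∎

## 7. Proof of Theorem 1

The passage from circle averages to counts follows the method of [EMa, AFM].

**Part (a).** Let $R=2^t\ge1$. Consider a pair with $R/2\le|z|\le R$, $|w|\le|z|$ and $|z\wedge w|\le A$. If $\theta$ is within $R^{-2}$ of an angle making $z$ vertical, then $a_tr_\theta z$ and $a_tr_\theta w$ have length at most $L=2A+2$. So the number of such pairs is at most $CR^2\int N(\cdot,L)^2d\nu_t$. This is $O(R^2)$ by Theorem 2.

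If we count only pairs with $0<|z\wedge w|\le A$, for small $A$, we may restrict the integral to the set in Theorem 3 with $\epsilon=A$. Hölder's inequality then gains a positive power of $A$. Summing over dyadic ranges proves (a).

**Part (b).** Let $R=2^t$ run through a regular sequence, and let $I=[-A,A]$. We show that the measures
$$m_R=R^{-2}\sum_{z,w\in\mathrm{Hol}(x),\ z\wedge w\in I}\delta_{(z/R,\;w/R,\;z\wedge w)}$$
converge vaguely to a measure $m$ that depends only on $\mathcal M$ and $I$.

By (a), the region $|z|,|w|\le\epsilon$ has $m_R$-mass $O(\epsilon^2)$. Using symmetry and a partition of unity, it is enough to treat a test function $\psi\in C_c(\mathbb R^5)$ that vanishes near $\{z=0\}$. Fix a nonnegative $\chi\in C_c(\mathbb R)$ of integral 1, and define the boundedly supported function
$$f_\theta(z,w)=\max(z_2,0)\,\chi(z_1)\,\psi\big(r_{-\theta}(0,z_2),\,r_{-\theta}(0,w_2),\,z\wedge w\big)\,1_I(z\wedge w).$$
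If $z'=a_tr_\theta z$, then $|dz_1'/d\theta|=R^2|z_2'|$. Changing variables gives
$$\int_0^{2\pi}f_\theta(a_tr_\theta z,a_tr_\theta w)\,d\theta=R^{-2}1_I(z\wedge w)\big(\psi(z/R,w/R,z\wedge w)+o(1)\big).$$
The error is uniform, and it vanishes unless $|z|,|w|\le CR$. Put $\hat f_\theta(y)=\sum_{z,w\in\mathrm{Hol}(y)}f_\theta(z,w)$. Summing over pairs and using (a),
$$m_R(\psi)=\int_0^{2\pi}\hat f_\theta(a_tr_\theta x)\,d\theta+o(1).$$
Three facts let us pass to the limit.

*Equidistribution.* The law of $(\theta,a_tr_\theta x)$ tends to $\frac{d\theta}{2\pi}\times\mu$. Indeed, any limit of the part of $\nu_t$ coming from a fixed arc is $u_s$-invariant and dominated by $\mu$. Since $\mu$ is $u_s$-ergodic, that limit is a multiple of $\mu$.

*Continuity.* Consider the analytic functions $\mathrm{hol}(\beta)-\mathrm{hol}(\beta')$ and $\mathrm{hol}(\beta)\wedge\mathrm{hol}(\beta')-q$, for $q\in\{0,\pm A\}$. For $\mu$-almost every $y$, each of these that vanishes at $y$ vanishes near $y$ in $\mathcal M$.

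Saddle connections always persist under small deformations. Near such a $y$ in $\mathcal M$, no new ones of bounded length appear. A new one would be homotopic to a chain of at least two parallel saddle connections of $y$. That chain stays parallel, hence geodesic, which contradicts uniqueness of geodesics in a homotopy class. So $\hat f$ is continuous on $S^1\times\mathcal M$ at almost every point.

*Uniform integrability.* We have $|\hat f_\theta|\le CN(\cdot,L)^2$ for some $L$, and Theorem 2 applies.

It follows that
$$m_R(\psi)\to m(\psi)=\int_0^{2\pi}\!\!\int\hat f_\theta\,d\mu\,d\theta .$$

The sequence $2^sR$ is also regular, since $\nu_{t+s}=(a_s)_*\nu_t$. Hence $m$ is homogeneous of degree 2 in $(z,w)$. Any Borel set that meets each ray $\{(\lambda z,\lambda w,q):\lambda>0\}$ at most once is therefore $m$-null. In particular $\{|z|^2+|w|^2=1\}$ is null, which gives the first limit in (b).

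For the second limit, take $A>s$. The measure $m$ is carried by parallel pairs $(z,w)$. It gives no mass to $\{z=0\}\cup\{w=0\}$, because $\mu$-almost no surface has a horizontal saddle connection. So the region
$$\{|z|,|w|\le1,\ \langle z,w\rangle>0,\ |q|\le s|z||w|\}$$
has $m$-null boundary. Since $R^2\sin(s/R^2)\to s$, the second limit follows. ∎

## 8. Proof of Theorem 4

Square-tiled surfaces with a single horizontal cylinder are dense after normalizing area [DGZZ]. Marked points can be placed on the boundary of the cylinder, which may be taken arbitrarily long. Fix such a surface $x_0$. It has $k=d-1\ge2$ horizontal saddle connections $\gamma_i$, independent in $\Lambda$, with lengths $\lambda_i^0$.

**A compact family.** Let $\lambda$ range over a small closed ball about $\lambda^0$. Let $\tau\in\mathbb R^k$ satisfy $\sum\tau_i=0$ and $\sum|\tau_i|=1$. Form a surface from the polygon of $x_0$ by giving $\gamma_i$ holonomy $(\lambda_i,\tau_i)$ and the lateral sides holonomy $(0,3)$. Let $Y(\lambda,\tau)$ be the complement of the maximal horizontal cylinder through the middle of the polygon. It has positive area, since $\tau\ne0$.

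The region $Y(\lambda,\tau)$ contains a cylinder. Indeed, by [SW] the horocycle orbit closure of the surface contains a horizontally periodic surface. The middle cylinder persists there with the same area, so that surface has a second horizontal cylinder. This second cylinder persists on nearby points of the horocycle orbit, and remains disjoint from the first.

By compactness and persistence of cylinders, there is $B$ such that every $Y(\lambda,\tau)$ contains a cylinder whose core, and one of whose crossing saddle connections, have length at most $B$.

**Perturbing $x_0$.** Let $x'$ be close to $x_0$, and outside the nowhere dense set where all the $\gamma_i$ are parallel. After a small rotation, $x'$ contains a copy of $\mathrm{diag}(1,\epsilon)Y(\lambda,\tau)$, where $\epsilon\to0$ as $x'\to x_0$. Twisting in the cylinder found above gives, for any fixed $J$, at least $J$ distinct holonomy vectors of length at most $BJ$. Their vertical parts tend to 0 as $x'\to x_0$.

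Apply this to $x'=gx$, with $g$ in the Veech group of $x_0$ and $x$ close to $x_0$. Put $v=g^{-1}(1,0)$. For fixed $R$, we get $\lfloor R/(2B|v|)\rfloor$ holonomy vectors on $x$, of length at most $R/2+o(1)$ and within $o(1)$ of the line $\mathbb Rv$. Their mutual cross products tend to 0, and different lines give different vectors.

The number of these lines with $|v|\le r$ grows quadratically in $r$ [Ve]. So, for fixed $A>0$ and large $R$, all $x$ in a dense open subset of some neighbourhood of $x_0$ satisfy
$$N_A(x,R)\ge\sum_{\mathbb Rv}\lfloor R/(2B|v|)\rfloor^2\ge c(x_0)R^2\log R .$$
Hence, for each $j$, the set of $x$ with $N_{1/j}(x,R)>jR^2\psi(R)$ for some $R\ge j$ has dense interior. The intersection of these sets is residual. ∎
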